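# The classification of trigonometric and elliptic solutions of the WDVV equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hertling proved that semisimple polynomial Frobenius manifolds with positive degrees come from finite Coxeter groups. We prove the conjectured trigonometric and elliptic analogues in all dimensions. The trigonometric ones are exactly the products of the Dubrovin–Zhang manifolds of extended affine Weyl groups. The elliptic ones come, up to twisting, from the finitely many elliptic root systems of codimension one.

## 1. Introduction

### 1.1. The problem and earlier results

We follow the conventions of [D]. A Frobenius manifold has a flat metric $\eta$, a product $\circ$ with structure constants $c_{ijk}=\partial_i\partial_j\partial_kF$, a flat unit $e$ and an Euler field $E$. Its intersection form $g(\alpha,\beta)=i_E(\alpha\circ\beta)$ is flat wherever it is nondegenerate. *Semisimple* means generically semisimple. An *equivalence* is a biholomorphism that preserves $\circ,e,E$ and multiplies $\eta$ by a constant.

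Suppose that, in flat coordinates $t^1,\dots,t^l,s^1,\dots,s^p$,
$$E=\sum_i d_it^i\,\partial_{t^i}+\sum_a r_a\,\partial_{s^a},\qquad d_i>0,$$
and that the $c_{ijk}$ are polynomial in $t$. We call the manifold

- *polynomial* if $p=0$;
- *trigonometric* if $p\ge1$, all $r_a>0$, and $c_{ijk}\in\mathbb C[t,e^{s^1},\dots,e^{s^p}]$;
- *elliptic* if $p=1$, $r_1=0$, and the coefficients of the $c_{ijk}$ are holomorphic functions of $\tau=s^1$ on a disc $D$.

In the first two cases the underlying space is $\mathbb C^{l+p}$, and in the third it is $\mathbb C^l\times D$. No modularity is assumed.

Dubrovin [D] conjectured that solutions with good analytic properties have discrete monodromy. Hertling [H] proved that the semisimple polynomial ones are products of orbit spaces of finite Coxeter groups. Trigonometric examples come from extended affine Weyl groups [DZ], and elliptic examples from Jacobi groups [Sa, Sk]. Morrison and Strachan [MS] state the conjecture that these constructions give all solutions in their classes, and record it as unproved.

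The best results that I know are the following.

- The trigonometric conjecture holds in dimension at most 3 ([D, Appendix A], [DZ, Introduction]).
- Rossi [R] determined which orbifold projective lines have trigonometric quantum cohomology. These Frobenius manifolds are determined by suitable initial conditions [IST].
- In the elliptic case, dimension 3 reduces to the Chazy equation [D, Appendix C]. The modular solutions of dimensions 3 and 4 are classified in [MS].

We prove both conjectures in every dimension.

### 1.2. Results

Let $R$ be an irreducible reduced root system of rank $l$, with Weyl group $W$, weight lattice $P$ and fundamental weights $\omega_j$, numbered as in [B]. Then $\mathbb C[P]^W=\mathbb C[y_1,\dots,y_l]$, where $y_j$ is the orbit sum of $e^{\omega_j}$. Define a cometric by $h_R(de^\lambda,de^\mu)=(\lambda,\mu)e^{\lambda+\mu}$.

Choose a vertex $k$ and put $\kappa=(\omega_k,\omega_k)$. On $\mathbb C^{l+1}$, with coordinates $y_1,\dots,y_l,s$, put
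$$g=-h_R+\kappa^{-1}\partial_s\otimes\partial_s,\qquad E=\kappa^{-1}\partial_s,\qquad \tilde y_j=e^{(\omega_j,\omega_k)s}y_j. \tag{1}$$
Let $e=\partial/\partial\tilde y_k$ in the coordinates $(\tilde y,s)$. Dubrovin and Zhang [DZ, Theorem 2.1] proved that $g,E,e$ belong to a trigonometric Frobenius manifold $M(R,k)$ when $(R,k)$ is one of
$$(A_l,\text{any }k),\ (B_l,l-1),\ (C_l,l),\ (D_l,l-2),\ (E_{6,7,8},4),\ (F_4,2),\ (G_2,2). \tag{2}$$
These manifolds are semisimple (see also [BvG, Theorem 2.1]).

**Theorem 1.** *Every semisimple trigonometric Frobenius manifold is a product of $p$ factors, each equivalent to some $M(R,k)$ with $(R,k)$ in (2).*

*For $p=1$, the number of equivalence classes in dimension $n=2,\dots,9$ is $1,3,4,6,6,7,8,8$. For $n\ge10$ it is $\lfloor n/2\rfloor+3$.*

For the elliptic case, regard $R$ as a set of linear functions on a complex vector space $V$ with a $W$-invariant form. Consider a set of functions $\alpha(x)+a+b\tau$, with $\alpha\in R$ and $a,b\in\mathbb Q$. Take the reflections in their zero sets for the metric
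$$2\,du\,d\tau-(dx,dx)\quad\text{on }\mathbb C\times V\times\{\operatorname{Im}\tau>0\}. \tag{3}$$
The set is an *elliptic root system* if it projects onto $R$, is stable under these reflections, and generates a lattice of rank $\dim V+2$. The reflections generate its *Jacobi group*.

The invariant theta functions, that is, the invariant holomorphic eigenfunctions of $\partial_u$, span a graded polynomial algebra over the functions of $\tau$. Its spectrum is the orbit space. The root system has *codimension one* if exactly one generator has top degree.

There are finitely many elliptic root systems of codimension one. For each of them the orbit space is a Frobenius manifold. Its intersection form is given by (3), and its Euler field is the multiple of $\partial_u$ for which the top degree is 1. These results are due to Saito and Satake [Sa, Sk].

If $f(\tau)$ is an affine function without zeros on $D$, then replacing $\eta$ by $\eta/f^2$ and keeping $\circ,e,E$ turns an elliptic Frobenius manifold into another one [D, Appendix B]. We call this a *twist*.

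**Theorem 2.** *After shrinking $D$ and twisting, every semisimple elliptic Frobenius manifold is equivalent to an open part of the Saito–Satake manifold of an elliptic root system of codimension one. In particular, there are only finitely many, in all dimensions together, up to twist, equivalence and analytic continuation.*

### 1.3. Method

Dubrovin, Zhang and Zuo [DZZ] consider the metric (1) for an arbitrary vertex. Their key step is to make it linear in the marked invariant, which produces a flat pencil. Following them, we allow an arbitrary vertex in Theorem 3. The intersection form of any Frobenius manifold is linear in the unit coordinate, and this forces its discriminant to be reduced and of maximal degree. We then recover the group and the marked vertex from the metric alone.

**Theorem 3.** *Give $z^1,\dots,z^l$ positive rational degrees $w_i$. Let $h=(h^{ij})$ be a polynomial cometric on $\mathbb C^l$, and put $\delta=\det h$. Assume:*

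- **(H1)** *$\deg h^{ij}\le w_i+w_j$, and $\delta$ is squarefree of degree $2\sum w_i$;*
- **(H2)** *the vector field $h(d\delta)$ vanishes on $\{\delta=0\}$;*
- **(H3)** *$h$ is flat on $\{\delta\ne0\}$;*
- **(H4)** *there is a constant $c$ such that $h^{1j}=c\,w_jz^1z^j+(\text{terms of lower degree})$ for all $j$.*

*Then there are an irreducible reduced root system $R$, a vertex $k$, and an isomorphism $\mathbb C[z]\cong\mathbb C[P]^W$ under which*
$$h=\frac{cw_1}{\kappa}\,h_R,\qquad \deg y_j=w_1\frac{(\omega_j,\omega_k)}{\kappa}.$$
*The leading forms of the $y_j$ freely generate the graded ring $\mathbb C[z]$.*

Soukhanov [So] studied cometrics with conditions like (H1) and (H2) through their branched double covers. Our main new step is a degree estimate on a larger cover (Lemma 5). It lets us apply the following two theorems, in which $U$ is a smooth quasi-projective variety.

**Theorem A** ([BDDM, Theorem B], extending [BKT]). *If $\pi_1(U)$ has a complex linear representation with infinite image, then $\operatorname{Sym}^k\Omega^1_U$ has a nonzero algebraic section for some $k\ge1$.*

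**Theorem B** ([CDY, Corollary B]). *Suppose that $\pi_1(U)$ has a Zariski dense representation in a complex semisimple group of positive dimension. Then there are a finite étale cover $\hat U\to U$, a proper birational morphism $\hat U'\to\hat U$, and a dominant morphism from $\hat U'$ to a positive-dimensional variety of log general type.*

We also use standard facts about slopes on normal complex projective varieties. Semistability is preserved by finite pullback and by tensor operations. If all nonzero subsheaves of a sheaf have negative degree, then its positive symmetric powers have no nonzero sections. These facts follow from the case of curves by Flenner's restriction theorem [F].

## 2. Mirror metrics

**Lemma 4.** *Let $h$ be a holomorphic cometric whose determinant $\delta$ vanishes to first order along a smooth hypersurface. Suppose that $h(d\delta)=0$ on this hypersurface. Then $h$ is holomorphic and nondegenerate on the double cover $\rho^2=\delta$.*

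*Proof.* Use local coordinates $\delta,x_2,\dots,x_m$. The functions
$$h(d\rho,d\rho)=\frac{h(d\delta,d\delta)}{4\delta},\qquad h(d\rho,dx_i)=\frac{h(d\delta,dx_i)}{2\rho}$$
are holomorphic. The new determinant is a unit times $\delta/4\rho^2$. ∎

Let $X$ be a weighted projective space, and let $H$ be a prime divisor or empty. Let $\mathcal E_X$ be the reflexive sheaf of 1-forms with logarithmic poles along $H$. Assume:

**(N)** Every nonzero subsheaf of $\mathcal E_X$ has negative degree.

A *mirror metric* is a flat rational cometric $h$ on $X$ with the following two properties. They are required outside a set of codimension two, for some divisor $B$ that does not have $H$ as a component.

1. Away from $B$, the form $h$ is regular and nondegenerate on $\mathcal E_X$. Its Levi-Civita connection on $\mathcal E_X$ has no poles, even along $H$.
2. Along $B$, the form $h$ becomes regular and nondegenerate on the local double cover branched along $B$.

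The deck involution in the second property is an isometry fixing a hypersurface. Thus the holonomy around $B$ is an orthogonal reflection.

Let $\Gamma$ be the linear holonomy group. It is finitely generated, so by Selberg's lemma it has a torsion-free normal subgroup $\Gamma_0$ of finite index. Put $G=\Gamma/\Gamma_0$, and let $\pi:Y\to X$ be the corresponding normal projective $G$-cover. It has ramification index 2 over $B$ and is unramified over every other divisor.

There is therefore a smooth $G$-invariant open set $U\subset Y$, with complement of codimension at least two, on which
$$\mathcal E=\Omega^1_U(\log\pi^{-1}H)$$
carries a nondegenerate form $h$ and a flat holomorphic connection with monodromy group $\Gamma_0$. We freely remove further sets of codimension two from $U$.

Degrees on $Y$ are taken with respect to the pullback of an ample class on $X$. Flat bundles on $U$ have degree zero. Holomorphic sections of algebraic vector bundles on $U$ are algebraic, by reflexive extension to $Y$ and GAGA.

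**Lemma 5.** *Let $\mathcal F\subset\mathcal E$ be a nonzero saturated $G$-invariant subsheaf. Then $\deg\mathcal F\le0$. If equality holds, then $\mathcal E=\mathcal F\oplus\mathcal F^\perp$ outside codimension two, and the projector onto $\mathcal F$ descends to an endomorphism of $\mathcal E_X$.*

*Proof.* First suppose that $\mathcal F$ is isotropic. By Galois descent, it agrees generically with $\pi^*\mathcal F_X$ for a saturated subsheaf $\mathcal F_X\subset\mathcal E_X$. We claim that $\pi^*\mathcal F_X\to\mathcal F$ is an isomorphism in codimension one. Only the ramification divisors need checking.

At a general point of such a divisor, the inertia involution $\iota$ acts on the fibre of $\mathcal E$ as a reflection. Its $(-1)$-eigenline is not isotropic. The fibre of $\mathcal F$ is isotropic and $\iota$-stable, so $\iota$ acts trivially on it. Averaging gives an $\iota$-invariant local frame of $\mathcal F$. Invariant holomorphic 1-forms are pullbacks of holomorphic 1-forms, and the claim follows. By (N),
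$$\deg\mathcal F=|G|\deg\mathcal F_X<0.$$

In general, put $\mathcal K=\mathcal F\cap\mathcal F^\perp$. This subsheaf is saturated, invariant and isotropic, so it is zero or has negative degree. The form induced on $\mathcal F/\mathcal K$ is generically nondegenerate. Its determinant is a nonzero section of $\det(\mathcal F/\mathcal K)^{-2}$. Hence $\deg(\mathcal F/\mathcal K)\le0$, with equality only if that section has no zero divisor.

It follows that $\deg\mathcal F\le0$, and that equality forces $h|_{\mathcal F}$ to be nondegenerate in codimension one. In that case the orthogonal projector is $G$-equivariant. It therefore acts on $(\pi_*\mathcal E)^G$, which equals $\mathcal E_X$ in codimension one. It extends over $X$ because $\mathcal E_X$ is reflexive. ∎

## 3. Proof of Theorem 3

Rescale the $w_i$ to be integers with greatest common divisor 1, and rescale $c$ inversely. Note that $c\neq0$, since otherwise $\deg\delta<2\sum w_i$.

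### Step 1. The metric at infinity

Let $X=\mathbb P(1,w_1,\dots,w_l)=\mathbb C^l\sqcup H$. Choose a Laurent monomial $\sigma$ in $z$ of degree $-1$, and a basis $\zeta_2,\dots,\zeta_l$ of the group of Laurent monomials of degree 0. Then $(\sigma,\zeta)$ are coordinates near a general point of $H=\{\sigma=0\}$, and
$$\operatorname{ord}_Hf=-\deg f,\qquad \varepsilon:=\sum_i w_iz^i\partial_{z^i}=-\sigma\partial_\sigma .$$
The forms $\sigma^{w_i}dz^i$ are a frame of $\mathcal E_X$ there. Consequently
$$\mathcal E_X=\bigoplus_i\mathcal O_X(-w_iH)\,dz^i, \tag{4}$$
which gives (N). By (H1), $h$ is regular and nondegenerate on $\mathcal E_X$ at a general point of $H$.

We check that the connection has no pole along $H$. Use the commuting logarithmic frame $Z_1=\sigma\partial_\sigma$, $Z_a=\partial/\partial\zeta_a$. Write $\langle\,,\rangle$ for the metric inverse to $h$, and put $\beta=\langle Z_1,\cdot\rangle$. Condition (H4) says that
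$$h(d\log z^1)=c\,\varepsilon+\sigma\cdot(\text{a logarithmic vector field}). \tag{5}$$
Hence $\beta=-c^{-1}d\log z^1+\sigma\cdot(\text{a logarithmic form})$. So $d\beta$ is divisible by $\sigma$ as a logarithmic 2-form.

Koszul's formula gives, for all $a$ and $b$,
$$2\langle\nabla_{Z_1}Z_a,Z_b\rangle=Z_1\langle Z_a,Z_b\rangle+d\beta(Z_a,Z_b).$$
Both terms are divisible by $\sigma$, so $\nabla_{\partial_\sigma}$ is regular. The other components of the connection are regular by Koszul's formula as well. Together with Lemma 4, this shows that $h$ is a mirror metric, with $B$ the closure of $\{\delta=0\}$.

### Step 2. The holonomy is finite

We claim that every nonzero subsheaf of $\Omega^1_U$ has negative degree.

Otherwise the maximal destabilizing subsheaf $\mathcal F'\subset\Omega^1_U$ has degree at least 0. It is $G$-invariant by uniqueness. By Lemma 5, its saturation $\mathcal F$ in $\mathcal E$ has degree 0, so $\mathcal F=\mathcal F'$ in codimension one. We obtain a nonzero projector $\Pi$ of $\mathcal E_X$ whose image consists of forms without residue along $H$.

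By (4),
$$\Pi(dz^j)=\sum_i\Pi^j_i\,dz^i,$$
where $\Pi_i^j$ is a polynomial of degree at most $w_j-w_i$. In particular $\Pi^j_j$ is constant. The residue of $\sigma^{w_j}\Pi(dz^j)$ vanishes, which means that
$$\deg\sum_iw_iz^i\,\Pi^j_i<w_j .$$
The coefficient of the monomial $z^j$ in this sum is $w_j\Pi^j_j$. Thus $\Pi_j^j=0$ for all $j$, and $\operatorname{tr}\Pi=0$. This is impossible for a nonzero projector, and the claim is proved.

It follows that $U$ has no nonzero symmetric differentials. By Theorem A, $\Gamma_0$ is finite, and hence trivial. So $G=\Gamma$, and $\mathcal E$ has a global parallel frame.

### Step 3. The cover is a torus

Let $Y_0=\pi^{-1}(\mathbb C^l)$, a normal affine variety. Let $V$ be the $l$-dimensional space of parallel vector fields on $U$. These fields commute and act as derivations of $\mathcal O(Y_0)$. Being logarithmic, they preserve the finite-dimensional spaces of functions with bounded pole order along $\pi^{-1}H$. Thus $\mathcal O(Y_0)$ is a sum of generalized joint eigenspaces of $V$.

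In local flat coordinates, a joint eigenfunction with eigenvalue $\lambda\in V^*$ is a constant times $\exp\lambda(x)$. Each eigenspace is therefore a line $\mathbb Cf_\lambda$. The function $f_\lambda$ has no zeros on $U\cap Y_0$, so it is a unit of $\mathcal O(Y_0)$.

Suppose that some generalized eigenspace is larger than the eigenspace. After dividing by $f_\lambda$, we find a nonconstant $f\in\mathcal O(Y_0)$ with $\xi f$ constant for all $\xi\in V$. Then $df$ is parallel, and hence logarithmic. So $f$ has no poles on $Y$ and is constant, a contradiction.

Normalize the $f_\lambda$ to equal 1 at a base point. Then $\mathcal O(Y_0)=\mathbb C[\Lambda]$ for a subgroup $\Lambda\subset V^*$. This group is finitely generated, of rank $\dim Y_0=l$. It spans $V^*$, because differentials of functions span the cotangent space. Therefore $Y_0$ is the algebraic torus
$$V/L,\qquad L=\{v\in V:\lambda(v)\in2\pi i\mathbb Z\text{ for all }\lambda\in\Lambda\},$$
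and the metric is translation invariant.

### Step 4. The affine Weyl group

Let $W_a$ be the group of all lifts to $V$ of elements of $G$. It acts by affine isometries. Its translation subgroup is $L$, because $G=\Gamma$ acts faithfully on parallel fields.

The group $W_a$ is the deck group of a connected covering of $\mathbb C^l\setminus\{\delta=0\}$. The fundamental group of this complement is generated by meridians. Hence $W_a$ is generated by reflections.

Put $V_{\mathbb R}=L\otimes\mathbb R$. The finite group $G$ acts affinely on $V/V_{\mathbb R}$ and so has a fixed point. Thus $W_a$ preserves a translate of $V_{\mathbb R}$. For a $G$-invariant Euclidean structure, it acts there as a discrete cocompact reflection group.

By [B, VI, §2.5], $W_a$ is the affine Weyl group of a reduced root system $R$, with coroot lattice $L$. Placing the origin at a special point gives
$$\mathcal O(Y_0)=\mathbb C[P],\qquad \mathbb C[z]=\mathbb C[P]^W,\qquad h(de^\lambda,de^\mu)=b(\lambda,\mu)e^{\lambda+\mu},$$
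where $b$ is a nondegenerate $W$-invariant complex bilinear form.

### Step 5. The marked vertex

Fix a component $H'$ of $\pi^{-1}H$. The function $\deg=-\operatorname{ord}_{H'}$ extends the weighted degree to $\mathbb C[P]$. Put $\nu(\lambda)=\deg e^\lambda$, and let $v\in V$ be the field with $ve^\lambda=\nu(\lambda)e^\lambda$.

Pairing with the forms $d\log e^\lambda$ shows that $v-\varepsilon$ vanishes on $H'$ as a logarithmic field. Hence $vf=(\deg f)f+(\text{lower degree})$ for every $f\neq0$. In particular, an eigenfunction of $v$ has degree equal to its eigenvalue. Grouping terms by eigenvalue gives
$$\deg\sum_\lambda a_\lambda e^\lambda=\max\{\nu(\lambda):a_\lambda\ne0\}. \tag{6}$$

Choose simple roots with $\nu(\alpha_j)\ge0$. By (6), the orbit sum of a dominant weight $\lambda$ has degree $\nu(\lambda)$. Monomials in the $y_j$ are related to orbit sums unitriangularly in the dominance order. So the monomials of degree at most $N$ form a basis of the invariants of degree at most $N$, for every $N$. The leading forms $\bar y_j$ therefore freely generate the graded ring $\mathbb C[z]$. In particular $\nu(\omega_j)>0$ for all $j$.

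Write $z^1=\sum a_\lambda e^\lambda$. Applying (5) to $e^\mu$ gives
$$\sum_\lambda a_\lambda\, b(\lambda,\mu)\,e^\lambda=c\,\nu(\mu)\,z^1+(\text{lower degree}).$$
Every exponent $\lambda$ of top degree in $z^1$ therefore satisfies $b(\lambda,\cdot)=c\nu$. There is only one such exponent. Call it $\omega$. It is dominant, because its dominant conjugate also occurs in $z^1$ and has at least the same degree.

Write $\omega=\sum m_j\omega_j$. By $W$-invariance of $b$,
$$c\,\nu(\alpha_j)=b(\omega,\alpha_j)=\tfrac12m_j\,b(\alpha_j,\alpha_j),$$
and $b(\alpha_j,\alpha_j)\ne0$ by nondegeneracy. So $m_j>0$ implies $\nu(\alpha_j)>0$.

Every weight of $W\omega_j$ other than $\omega_j$ is at most $\omega_j-\alpha_j$ in the dominance order. Thus, whenever $m_j>0$, the only term of top degree in $y_j$ is $e^{\omega_j}$. It follows that
$$z^1=a_\omega\prod_j\bar y_j^{\,m_j}$$
in the graded ring. Since $z^1$ is irreducible, $\omega=\omega_k$ for some $k$.

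Distinct irreducible components of $R$ are $b$-orthogonal, whereas $b(\omega_k,\omega_j)=c\nu(\omega_j)\ne0$ for all $j$. So $R$ is irreducible, and $b$ is a multiple of $(\,,)$. The equality $b(\omega_k,\omega_k)=cw_1$ determines the multiple and gives both formulas of the theorem. ∎

## 4. The intersection form

In this section $M$ is semisimple, and trigonometric or elliptic. Give $\partial_{t^i}$ weight $d_i$ and $\partial_{s^a}$ weight 0. A function $f$ has degree $w$ if $Ef=wf$. In our coefficient rings, functions of negative degree vanish.

Put $\mathcal U=E\circ$. Near a semisimple point, the eigenvalues $u_i$ of $\mathcal U$ are coordinates, the $\partial/\partial u_i$ are the primitive idempotents, and $E=\sum u_i\,\partial/\partial u_i$ [D, Lecture 3].

**Lemma 6.** *All weights lie in $[0,1]$, and $\eta$ pairs weight $w$ with weight $1-w$. A trigonometric $M$ is a product of $p$ trigonometric manifolds, each with one exponential.*

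*Proof.* If a flat field $\xi$ has weight $w>1$, then $\operatorname{tr}(\xi\circ)^j$ has negative degree $j(1-w)$ for all $j\geq1$. So $\xi$ is nilpotent, contradicting semisimplicity.

The weights are symmetric under $w\mapsto 2-d-w$, where $d$ is the charge. Their maximum is 1, attained by $e$, and their minimum is 0. Hence $d=1$, and $c_{ijk}$ has degree $2$ minus the sum of the three weights.

Now let $M$ be trigonometric, so that functions of degree zero are constant. By degrees, the $p$-dimensional space of flat fields of weight 1 is closed under $\circ$. It has no nilpotents, so it has a basis of flat orthogonal idempotents $e_1,\dots,e_p$.

Put $Q=e_a\circ$, and let $\nabla$ be the flat connection of $\eta$. The trilinear form $\eta((\nabla_\xi Q)\xi',\xi'')$ is totally symmetric, being a fourth derivative of $F$. Differentiating $Q^2=Q$ shows that it vanishes when $\xi',\xi''$ both lie in $\operatorname{im}Q$ or both lie in $\ker Q$. Among three vectors taken from these two summands, two lie in the same one. So $\nabla Q=0$.

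The flat space thus splits into orthogonal graded blocks. By the symmetry of $\nabla c$, the structure constants of a block depend only on its own coordinates. Each block has one coordinate of weight 1, and hence one coordinate $s$ of weight 0.

The exponents $\sum k_as^a$ occurring in a block are proportional to $s$. They are therefore nonnegative integer multiples of a single primitive one, which we take as $s$. It satisfies $Es>0$.

Some nonzero exponent does occur. Otherwise $\partial_kc_{sij}=\partial_sc_{kij}=0$, so the $c_{sij}$ are constant. Degrees then give $\partial_s\circ\partial_s=0$, which is impossible. ∎

From now on $p=1$. Put $n=l+1$, $t^n=s^1$, $d_n=0$ and $r=r_1$. Normalize so that $e=\partial_1$ and $\eta(e,\cdot)=dt^n$. Then
$$1=d_1>d_i>0\quad(2\le i\le l),\qquad 2\sum_i d_i=n,$$
$$\deg g^{ij}=d_i+d_j,\qquad g(dt^n)=E,\qquad \partial_1g^{ij}=\eta^{ij}. \tag{7}$$

**Lemma 7.**

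1. *The numbers $d_i$ and $r$ are rational.*
2. *The function $\Delta=\det g$ is a polynomial of degree $n$ in $t^1$ with constant leading coefficient. It is squarefree on every slice $t^n=\mathrm{const}$, after shrinking $D$ in the elliptic case. Moreover $g(d\Delta)=0$ on $\{\Delta=0\}$.*
3. *Any Frobenius structure with the same $g$ and $e$ coincides with the given one.*

*Proof.* (1) The homogeneity of the monomials of the $c_{ijk}$, together with $d_1=1$, is a rational linear system for $(d_i,r)$. Suppose that another solution defines a field $E'$. Then $E-E'$ preserves $\circ$, so it has constant components in the coordinates $u_i$. It also commutes with $E=\sum u_i\,\partial/\partial u_i$, so it is zero. The solution is thus unique, and hence rational.

(2) We have $g=\mathcal U\eta^{-1}$ and $\mathcal U=t^1\,\mathrm{Id}+\mathcal U_0$, with $\mathcal U_0$ independent of $t^1$. This gives the first assertion.

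The eigenvalues of $\mathcal U$ are generically distinct on each slice. In the trigonometric case this holds because the flow of $E$ permutes the slices transitively. In the elliptic case it holds after shrinking $D$. So $\Delta$ is squarefree on each slice.

At a general point of $\{\Delta=0\}$ the eigenvalues are still distinct, because their differences do not depend on $t^1$. There $\Delta$ is a unit times some $u_i$, and $g(du_i)=u_i\,\eta^{-1}(du_i)$.

(3) We recover $\eta^{-1}=\mathcal L_eg$, then $\mathcal U=g\eta$ and $E=\mathcal Ue$. At a general point $e,\mathcal Ue,\dots,\mathcal U^{n-1}e$ is a basis, and $\mathcal U^ie\circ\mathcal U^je=\mathcal U^{i+j}e$. ∎

## 5. Proof of Theorem 1

By Lemma 6 we may assume $p=1$. Put $q=e^{t^n}$ and $z^i=t^ie^{-d_it^n/r}$ for $i\le l$. By (7), in the coordinates $(z,t^n)$ we have $E=r\partial_{t^n}$ and
$$g=h+r\,\partial_{t^n}\otimes\partial_{t^n},\qquad h^{ij}(z)=g^{ij}\big|_{t=z,\ q=1}-\frac{d_id_j}{r}z^iz^j .$$
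The cometric $h$ is flat because $g$ is. Its determinant is $r^{-1}\Delta|_{t^n=0}$. Since $\deg q=r>0$, Lemma 7 gives (H1) and (H2) with $w_i=d_i$.

To prove (H4), return to the flat coordinates. For $k\le l$,
$$\partial_kc_{nij}=q\,\partial_qc_{kij}.$$
So $c_{nij}|_{q=0}$ is constant. Its degree is $2-d_i-d_j$, so it vanishes unless $i=j=1$. It follows that
$$g(dt^1)=E\circ\partial_n\equiv t^1\partial_n\pmod q .$$
Thus $q$ divides $g^{1j}$ for $j\le l$. This is (H4), with $c=-1/r$.

Theorem 3 now gives $R$ and $k$, with $h=-h_R/(r\kappa)$. It also shows that the numbers $(\omega_j,\omega_k)/\kappa$ are a permutation of $d_1,\dots,d_l$. Only one of the $d_i$ equals 1, so
$$(\omega_j,\omega_k)<(\omega_k,\omega_k)\qquad\text{for all }j\ne k. \tag{8}$$

Suppose that $R$ is not of type $A$, and let $k_0$ be its vertex in (2). The plates of [B] give the following values, up to a common factor in each row.

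| $R$ | $(\omega_k,\omega_k)$ for $k=1,\dots,l$ | $(\omega_{k_0},\omega_k)$ for $k=1,\dots,l$ |
|---|---|---|
| $B_l$, $l\ge3$ | $1,\dots,l-1,\ l/4$ | $1,\dots,l-1,\ (l-1)/2$ |
| $C_l$, $l\ge2$ | $1,\dots,l$ | $1,\dots,l$ |
| $D_l$, $l\ge4$ | $1,\dots,l-2,\ l/4,\ l/4$ | $1,\dots,l-2,\ (l-2)/2,\ (l-2)/2$ |
| $E_6$ | $4/3,\ 2,\ 10/3,\ 6,\ 10/3,\ 4/3$ | $2,3,4,6,4,2$ |
| $E_7$ | $2,\ 7/2,\ 6,\ 12,\ 15/2,\ 4,\ 3/2$ | $4,6,8,12,9,6,3$ |
| $E_8$ | $4,8,14,30,20,12,6,2$ | $10,15,20,30,24,18,12,6$ |
| $F_4$ | $2,6,3,1$ | $3,6,4,2$ |
| $G_2$ | $2,6$ | $3,6$ |

In every case $(\omega_{k_0},\omega_k)\ge(\omega_k,\omega_k)$. So (8) forces $k=k_0$, and $(R,k)$ is in the list (2).

Put $s=t^n/(r\kappa)+a$, where $a$ is a constant. The functions $y_1,\dots,y_l,s$ are global coordinates on $M$. In these coordinates $E$ is the field in (1), and $g$ is $(r\kappa)^{-1}$ times the cometric in (1).

By degrees, $y_j$ is independent of $z^1$ for $j\ne k$, and $\partial y_k/\partial z^1$ is a nonzero constant $C$. Since $e=e^{-t^n/r}\partial_{z^1}$, we get
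$$e=Ce^{\kappa a}\,\partial/\partial\tilde y_k .$$
Choose $a$ so that $Ce^{\kappa a}=1$. After rescaling $\eta$, Lemma 7(3) identifies $M$ with $M(R,k)$.

It remains to count. The monodromy group of $g$ on $\mathbb C^n\setminus\{\Delta=0\}$ is the affine Weyl group, which determines $R$. In type $A_l$, the smallest positive degree is $1/\max(k,l+1-k)$. This determines $k$ up to the diagram symmetry $k\leftrightarrow l+1-k$, which is an equivalence. Counting the pairs in (2) gives the stated numbers. ∎

## 6. Proof of Theorem 2

Now $r=0$ and $t^n=\tau$. If $l=1$, then degrees and $\partial_1c_{ijk}=0$ give $\partial_\tau\circ\partial_\tau=0$. So $m:=l-1\ge1$. Let $w_i$ be coprime positive integers proportional to the $d_i$.

By (7), $E$ is a Killing field of $g$, is the gradient of $\tau$, and is null. A Killing gradient field is parallel. So $g$ has local flat coordinates $(u,x,\tau)$, with $x\in V=\mathbb C^m$, in which the metric is (3) and $E=\partial_u$. By Lemmas 4 and 7, such coordinates also exist on the double cover at smooth points of $\{\Delta=0\}$.

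Let $J$ be the monodromy group of these coordinates. It preserves $\tau$ and $\partial_u$. Since $M$ is simply connected, $J$ is generated by reflections. Their mirrors have the form $\alpha(x)+a+b\tau=0$, with $\alpha$ linear and $a,b\in\mathbb C$.

### Step 1. A mirror metric on the projectivized slice

Fix $\tau\in D$, and let $X=\mathbb P(w_1,\dots,w_l)$ be the space of $E$-orbits in $(\mathbb C^l\setminus0)\times\{\tau\}$. The metric $-(dx,dx)$ on this slice descends to a flat rational metric on $X$.

Near a general point of any divisor of $X$, a transversal $\{u=0\}$ in the slice, or in its double cover, is a cyclic branched cover of $X$. Its deck transformations are isometries of finite order fixing a hypersurface. Such an isometry has order at most 2. So we have a mirror metric on $X$, with $H=\emptyset$. Condition (N) follows from the Euler sequence of $X$. Take $\Gamma,\Gamma_0,G,Y,U$ as in Section 2.

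The sheaf $\mathcal E_X$ is indecomposable. This is clear for $m=1$. For $m\ge2$, choose a well-formed presentation $X=\operatorname{Proj}S$, with $S=\mathbb C[\xi_0,\dots,\xi_m]$ and $\deg\xi_i=a_i$. The graded module of the tangent sheaf is
$$S^{m+1}/S\cdot(a_0\xi_0,\dots,a_m\xi_m).$$
Its minimal presentation has one relation, so a nontrivial decomposition would have a free summand. In a suitable basis one entry of the relation would then vanish. The ideal $(\xi_0,\dots,\xi_m)$ would have $m$ generators, which is impossible.

Lemma 5 now gives:

**(∗)** Every nonzero $G$-invariant subsheaf of $\Omega^1_U$ of nonnegative degree has full rank.

In particular $\Omega_U^1$ is semistable of degree 0. Also $\Gamma$ acts irreducibly, since an invariant subspace defines a flat $G$-invariant subbundle.

### Step 2. The cover is an abelian variety

By irreducibility, the identity component $K$ of the Zariski closure of $\Gamma$ is reductive. We may choose $\Gamma_0\subset K$. Then $\Gamma_0$ is Zariski dense in $K$.

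Suppose that $K$ is not a torus. Apply Theorem B to the quotient of $K$ by its centre, and let $j>0$ be the dimension of the resulting variety of log general type. Pulling back its logarithmic pluricanonical forms gives a rank-one subsheaf of some $(\Omega^j_{\hat U})^{\otimes N}$ with two linearly independent sections. This subsheaf has positive degree, contradicting semistability. So $K$ is a torus, possibly trivial.

It follows that $U$ has a nonzero regular 1-form. Indeed, if $\Gamma_0$ is trivial we can take a parallel form. Otherwise $\Gamma_0$ is a nontrivial free abelian group, so $H^1(U,\mathbb Q)\neq0$, and Hodge theory supplies a form.

The subsheaf generated by global 1-forms is $G$-invariant and has nonnegative degree. By (∗), there are $m$ generically independent global forms. Their wedge product is a nonzero section of a line bundle of degree zero, so it has no zeros. Thus the tangent bundle of $U$ is trivial.

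Vector fields on $U$ extend to the normal variety $Y$. So $\operatorname{Aut}^0(Y)$ has dimension $m$ and has an open orbit containing $U$, with finite stabilizers.

General complete intersection curves through a fixed point of $U$ lie in $U$ and sweep out a dense set. They lift to complete curves through the identity of $\operatorname{Aut}^0(Y)$. The subgroup that these lifts generate is the image of a finite product of them and their inverses. It is therefore complete, so it is an abelian variety. Its orbit in $Y$ is dense and closed. Hence $Y$ is an abelian variety.

The metric on $Y$ is holomorphic and hence translation invariant. So the flat coordinates $x$ identify $X$ with the quotient of $V$ by a discrete cocompact group of affine isometries with finite linear part.

### Step 3. Theta functions

In local flat coordinates, $t^i=e^{d_iu}\theta_i(x,\tau)$. We first keep $\tau$ fixed.

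Outside a subset of codimension two in $V$, the charts of Step 1 give local lifts of $V\to X$ of this form. Two such lifts differ by a substitution $u\mapsto u+(\text{an affine function of }x)$. So the $\theta_i$ continue analytically along all paths avoiding that subset. Its complement is simply connected. The $\theta_i$ are therefore single-valued, and they extend to entire functions of $x$.

They have no common zero. Indeed, they have none in codimension one, and they represent the everywhere defined map $V\to X$.

Now let $\tau$ vary. After shrinking $D$, the $\theta_i$ are jointly holomorphic on the product of a small ball with $D$. By Hartogs' lemma they are holomorphic on $V\times D$. We obtain a surjective holomorphic map
$$\Theta:\mathbb C\times V\times D\longrightarrow(\mathbb C^l\setminus0)\times D .$$
It has discrete fibres, so it is open.

By analytic continuation, $\Theta$ is $J$-invariant and carries the constant cometric to $g$. It is thus a local isometry over $\{\Delta\ne0\}$. The preimage of this set is connected, so the fibres over it are exactly the $J$-orbits.

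A $J$-invariant theta function therefore descends to $\{\Delta\ne0\}$. It is locally bounded on $(\mathbb C^l\setminus0)\times D$ because $\Theta$ is open and surjective. So it extends to $M$. Being homogeneous, it is polynomial in $t$. Hence
$$\text{the algebra of $J$-invariant theta functions is }\ \mathcal O(D)[t^1,\dots,t^l]. \tag{9}$$

### Step 4. The elliptic root system

By Steps 2 and 3, for each $\tau$ the group $J$ acts on $V$ through a discrete cocompact group. Its linear part $W$ is finite, irreducible and generated by orthogonal reflections. It preserves a lattice of rank $2m$, so its real character is rational. Thus $W$ is the Weyl group of an irreducible reduced root system $R$. Let $V_{\mathbb Q}$ be the rational span of the coroots.

The elements of $J$ with trivial image in $W$ have the form
$$x\mapsto x+a+b\tau,\qquad u\mapsto u+(b,x)+\tfrac12(b,b)\tau+\text{const}, \tag{10}$$
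with $a,b\in V$. Let $L$ be the group of the functions $a+b\tau$ that occur.

Evaluation at any $\tau_0\in D$ is injective on $L$. Indeed, if $a+b\tau_0=0$, then invariance of $e^{u}\theta_1(x,\tau_0)$ forces $b=0$. Hence $L$ is free of rank $2m$.

The $W$-module $V_{\mathbb Q}$ is absolutely irreducible. Therefore
$$L\otimes\mathbb Q=V_{\mathbb Q}f_1\oplus V_{\mathbb Q}f_2$$
for two affine functions $f_1,f_2$ of $\tau$. Their values are linearly independent over $\mathbb R$ at each point of $D$.

The ratio $f_2/f_1$ is not constant. If it were, the alternating form $(b,a')-(b',a)$ would vanish on $L$. By (10), this form is proportional to the Chern class of the line bundle on $V/L$ of which $\theta_1^{w_2}$ and $\theta_2^{w_1}$ are sections. These two sections would then be proportional, contradicting the independence of $t^1$ and $t^2$.

Twist by $f=f_1$. This divides the metric (3) by $f^2$. A direct substitution shows that it takes the form (3) again in the coordinates
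$$\hat x=\frac xf,\qquad \hat u=u-\frac{f'\,(x,x)}{2f},\qquad \hat\tau=\int\frac{d\tau}{f^2}.$$
The ratio $f_2/f_1$ is a nonconstant affine function of $\hat\tau$. Take $\pm f_2/f_1$ as the new $\tau$, and rescale $u$ accordingly. We may then assume that $\operatorname{Im}\tau>0$ and $L\otimes\mathbb Q=V_{\mathbb Q}\oplus V_{\mathbb Q}\tau$.

The finite group $W$ acts affinely on the rational vector space $(V\oplus V\tau)/(L\otimes\mathbb Q)$, so it has a fixed point. After a coordinate change of the form (10), all mirrors of $J$ are therefore given by
$$\alpha(x)+a+b\tau=0,\qquad \alpha\in R,\quad a,b\in\mathbb Q .$$

The set of these functions is $J$-stable and projects onto $R$, since the reflections of $J$ generate $W$. Conjugating a reflection by $\lambda\in L$ changes $a+b\tau$ by $\pm\alpha(\lambda)$. Conversely, the product of two reflections with the same $\alpha$ gives an element of $L$. So the set generates a lattice of rank $m+2$.

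It is thus an elliptic root system with Jacobi group $J$. By (9), $M$ is the part of its orbit space over $D$. The root system has codimension one, because $d_1>d_i$ for $i>1$.

### Step 5. The unit

After rescaling $\eta$, our Frobenius structure and the Saito–Satake structure have the same $g$ and $E$. Let $e'$ be the unit of the latter. Since $[E,e']=-e'$, we have $e'=\varphi(\tau)e$ for some function $\varphi$ without zeros. From (7),
$$\mathcal L_{e'}g=\varphi\,\eta^{-1}-\varphi'\,(e\otimes E+E\otimes e),\qquad \mathcal L_{e'}\mathcal L_{e'}g=-4\varphi\varphi'\,e\otimes e .$$
An intersection form is linear along the unit, so the second expression vanishes. Hence $\varphi$ is constant.

The flow of $E$ preserves $g$ and rescales $e$, so we can make $\varphi=1$. Lemma 7(3) completes the proof. ∎
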